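\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title{On the normality of $K_2$-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $K_2$-regular commutative noetherian ring is
normal, and that so are the completions of its local rings. The ring
need not contain a field, and it need not be excellent.
\end{abstract}

\maketitle

\section*{Introduction}

A commutative ring $A$ is called $K_n$-regular if
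$K_n(A) \to K_n(A[t_1,\dots,t_r])$ is an isomorphism for all $r$.
Regular noetherian rings are $K_n$-regular for all $n$.
Vorst~\cite{vorst} conjectured that, conversely, a $K_{d+1}$-regular
algebra of dimension $d$ essentially of finite type over a field is
regular. This was proved in characteristic zero by Corti\~nas,
Haesemeyer, and Weibel~\cite{chw}, and over perfect fields by Kerz,
Strunk, and Tamme~\cite{kst}, building on work of Geisser and
Hesselholt~\cite{gh}.

A different problem is to decide what $K_n$-regularity for a fixed $n$
says about a ring of arbitrary dimension. It is classical that
$K_1$-regular rings are seminormal~\cite{swan}. Haesemeyer and
Weibel~\cite[Theorem~1.9]{hw} recently showed that a $K_2$-regular
noetherian ring is normal if it contains $\mathbb{Q}$ and has finite
normalization. In positive characteristic, their theorem covers only
two-dimensional rings with perfect residue fields at the maximal
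ideals, and it does not apply in mixed characteristic. We remove all of
these restrictions.

\begin{bigthm}\label{normal}
Every $K_2$-regular commutative noetherian ring is normal.
\end{bigthm}

The index $2$ cannot be lowered, since the ring $k[x,y]/(xy)$ over a
field $k$ is $K_1$-regular~\cite{vorst2}. The converse is false, since
there are normal surfaces that are not
$K_0$-regular~\cite{weibelanalytic}.

Let $NK_q(A)$ be the kernel of the map $K_q(A[t]) \to K_q(A)$ given by
$t \mapsto 0$. If $A$ is $K_n$-regular, then $NK_q(A) = 0$ for all
$q \leqslant n$; see~\cite[Theorem~V.8.6]{kbook}. Hence,
Theorem~\ref{normal} is a consequence of the following sharper result.

\begin{bigthm}\label{seminormal}
Let $A$ be a seminormal noetherian ring with $NK_2(A) = 0$. Then $A$ is
normal.
\end{bigthm}

The completion of a normal noetherian local ring need not be
normal~\cite[Appendix]{nagata}. We show that $K$-theory detects this
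failure as well.

\begin{bigthm}\label{analytic}
Let $A$ be a noetherian local ring with completion $\widehat{A}$. If
$A$ is $K_1$-regular, then $\widehat{A}$ is reduced and seminormal. If
$A$ is $K_2$-regular, then $\widehat{A}$ is normal.
\end{bigthm}

In particular, a $K_1$-regular noetherian local ring automatically has
finite normalization.

As in~\cite{vorst} and~\cite[Proposition~1.8]{hw}, we prove
Theorem~\ref{seminormal} by passing to a strictly henselian local ring
and exhibiting a non-zero class made from Dennis--Stein symbols. Two
difficulties arise outside characteristic zero. First, the ring may
have a single branch, with an inseparable extension of residue fields
as the only obstruction to normality. In this case, we construct a new
class by gluing. Second, if there are several branches, then the trace
in differential forms of the usual symbol may be zero. This happens for
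the symbol $\langle pt,y \rangle$ over $\Z[y]/(py)$. We therefore use a
secondary trace, defined relative to a map to a regular ring. It is
modelled on the description of $NK$ in characteristic zero by
Hochschild homology and $\operatorname{cdh}$-descent due to
Corti\~nas, Haesemeyer, Walker, and Weibel~\cite{chww}, but it requires
no resolution of singularities. For Theorem~\ref{analytic}, we combine
these traces with the method of analytic
isomorphisms~\cite{weibelanalytic} and with Gabber's local
uniformization theorem.

The same local analysis answers~\cite[Question~3.2]{hw}. Following
op.~cit., an algebra $A$ essentially of finite type over a field $F$ of
characteristic zero is called $1$-Du~Bois if the map from
$\Omega^q_{A/F}$ to the Du~Bois complex $\underline{\Omega}^q_{A/F}$ is
a quasi-isomorphism for $q \leqslant 1$.

\begin{bigthm}\label{dubois}
Let $A$ be essentially of finite type over a perfect field $F$. If $A$
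is seminormal and $\Omega^1_{A/F}$ is torsion-free, then $A$ is normal.
In particular, every $1$-Du~Bois algebra is normal.
\end{bigthm}

We do not know whether every $K_2$-regular noetherian ring is regular.
Shen~\cite{shen} has proved this for local complete intersections in
characteristic zero; see~\cite{hhw} and~\cite{ss} for toric and
quotient singularities.

All rings are commutative. A ring is seminormal if it is reduced and,
whenever $c^3 = e^2$, there is an element $b$ with $b^2 = c$ and
$b^3 = e$. We write $K(R)$ for the non-connective $K$-theory spectrum,
$NK(R)$ for the fiber of $K(R[t]) \to K(R)$, $L_{R/W}$ for the
cotangent complex, and $\Omega_R^q$ for $\Omega^q_{R/\Z}$. We regard
complexes as spectra. If $1-ab$ is a unit in $R$, then
$\langle a,b \rangle \in K_2(R)$ denotes the Dennis--Stein symbol. It
is equal to the Steinberg symbol $\{1-ab,b\}$ if $b$ is a
unit~\cite[III.5.11]{kbook}. We suppress signs that depend only on
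conventions.

\section{The trace maps}

For $r \in R$, let $[r]$ be the endomorphism of $NK(R)$ induced by
$t \mapsto rt$. This defines an action of the multiplicative monoid of
$R$ on $NK(R)$. The same monoid acts by multiplication on every complex
of $R$-modules, and the word \emph{equivariant} will refer to these
actions. Let $V_m$ be the endomorphism induced by $t \mapsto t^m$.

\begin{lemma}\label{primary}
There are natural equivariant maps
$$\tau^0 \colon NK(R) \to R[1], \qquad
\tau^1 \colon NK(R) \to L_{R/\Z}[2]$$
that factor naturally through $K(R[t]/(t^2),(t))$. On the homotopy
groups of the latter spectrum, they satisfy
$$\tau^0(1+at) = a, \qquad \tau^1\langle at,b \rangle = a\,db$$
for $a,b \in R$. For $m \geqslant 2$, the maps $\tau^i \circ V_m$ are
naturally null-homotopic.
\end{lemma}

\begin{proof}
Let $\HH$ denote derived Hochschild homology over $\Z$, and let
$K \to \HH$ be the Dennis trace; see~\cite{bgt} for its extension to
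non-connective $K$-theory. Let $M$ be a free $R$-module of rank one.
The Hochschild homology of the square-zero extension $R \oplus M$ is
graded by the number of tensor factors from $M$, and the summand of
degree one is $S^1_+ \otimes (\HH(R) \otimes_R M)$. Using the
projection $S^1_+ \to S^1$, we obtain a map
$$\HH(R \oplus M) \to \HH(R) \otimes_R M[1].$$
For $M = Rt$ and $\alpha \in \HH_*(R)$, it takes $\alpha\,dt$ to
$\alpha$ and $\alpha\,t$ to zero. The augmentation $\HH(R) \to R$ is
split by the unit, and the Hochschild--Kostant--Rosenberg filtration
gives a map from its fiber to $L_{R/\Z}[1]$. Altogether, we have maps
from $K(R \oplus M,M)$ to $M[1]$ and to $L_{R/\Z} \otimes_R M[2]$. They
are natural in the pair $(R,M)$, which for $M = Rt$ gives both
naturality in $R$ and equivariance.

The trace of a unit $u$ is $u^{-1}du$. The trace of
$\langle a,b \rangle$ is the class of $-(1-ab)^{-1}da \wedge db$.
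Indeed, it suffices to check this in the smooth ring
$\Z[a,b,(1-ab)^{-1}]$, and there we may invert $b$. The two formulas
follow. Finally, for $m \geqslant 2$, the map $R[t] \to R[t]/(t^2)$
that takes $t$ to $t^m$ factors through the augmentation $R[t] \to R$.
\end{proof}

Now let $f \colon R \to V$ be a map to a regular noetherian ring. Since
$NK(V) \simeq 0$, the cofiber of $NK(R) \to NK(V)$ is $NK(R)[1]$.
Hence, on passing to cofibers, $\tau^0$ induces a map
$$\sigma^0 \colon NK(R) \to V/f(R).$$
By a \emph{presentation} of $f$ we mean a ring homomorphism $W \to W'$
together with surjections $W \to R$ and $W' \to V$ compatible with $f$.
Let $I$ and $I'$ be the kernels of these surjections, and put
$$Q = \operatorname{coker}(I/I^2 \to I'/I'^2).$$
The cofiber of $L_{R/W} \to L_{V/W'}$ has no homology in degrees
$\leqslant 0$, and its homology in degree $1$ is $Q$. It receives a map
from the cofiber of $L_{R/\Z} \to L_{V/\Z}$. Therefore, $\tau^1$
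induces a map
$$\sigma^1 \colon NK(R) \to Q[2].$$
The maps $\sigma^0$ and $\sigma^1$ are equivariant, they are natural in
$f$ and its presentation, and their composites with $V_m$ are zero for
$m \geqslant 2$.

\begin{lemma}\label{secondary}
Let $f \colon R \to V$ be as above.
\begin{enumerate}
\item[(i)] Let $c,e \in R$ and $b \in V$ satisfy $c^3 = e^2$,
$f(c) = b^2$, and $f(e) = b^3$. Then the class of $b$ is in the image
of $\sigma^0 \colon NK_0(R) \to V/f(R)$.
\item[(ii)] Suppose that $W' = W_1 \times W_2$ and
$I' = I_1 \times I_2$. Let $x,y \in W$ be such that $xy \in I$, such
that $y$ maps into $I_1$, and such that $x$ maps into $I_2$. Then
$\sigma^1\langle xt,y \rangle$ is the class in $Q$ of
$(xy,0) \in I_1/I_1^2 \oplus I_2/I_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By naturality, we need only treat the universal cases.

For~(i), let $R = \Z[b^2,b^3]$ and $V = \Z[b]$, and consider the Milnor
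square defined by the common ideal $b^2V$. By excision in low degrees,
the map from the cofiber of $NK(R) \to NK(V)$ to the cofiber of
$NK(\Z) \to NK(V/b^2)$ is an isomorphism on $\pi_1$. The map
$V/R \to (V/b^2)/\Z$ is also an isomorphism. Since
$1+bt \in NK_1(V/b^2)$ has $\tau^0(1+bt) = b$, the claim follows.

For~(ii), let $W = W_1 = W_2 = \Z[x,y]$, $I = (xy)$, $I_1 = (y)$, and
$I_2 = (x)$. Then $L_{R/\Z}$ and $L_{V/\Z}$ are the complexes
$$I/I^2 \xrightarrow{\;d\;} \Omega^1_W \otimes_W R, \qquad
I'/I'^2 \xrightarrow{\;d\;} \Omega^1_W \otimes_W V,$$
and the maps to $L_{R/W}$ and $L_{V/W'}$ are the projections onto the
left-hand terms. The second differential is injective, so the first
homology group of the cofiber of $L_{R/\Z} \to L_{V/\Z}$ is the kernel
of $\Omega^1_R \to \Omega^1_V$. The image of $\langle xt,y \rangle$ in
this kernel is $x\,dy$ by Lemma~\ref{primary}. In
$\Omega^1_W \otimes_W V$, this form becomes $(x\,dy,0) = d(xy,0)$,
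which proves~(ii).
\end{proof}

We will use the following form of van der Kallen's \'etale base change
theorem.

\begin{lemma}\label{etale}
Let $R$ be a reduced noetherian ring, and let $S$ be the strict
henselization of a local ring of $R$. Then the abelian group $NK_2(S)$
is generated by the elements $V_m[s]\xi$ with $m \geqslant 1$,
$s \in S$, and $\xi$ in the image of $NK_2(R)$.
\end{lemma}

\begin{proof}
For every ring $R'$, the group $NK_2(R')$ is a continuous module over
the ring of big Witt vectors of $R'$. The Witt vector $1 - sT^m$ acts
as $V_m[s]F_m$, where $F_m$ is the transfer along $t \mapsto t^m$,
which is natural in $R'$; see~\cite{weibelmodule}. If $R'$ is \'etale
over $R$, then this module is generated by the image of $NK_2(R)$
by~\cite[Theorem~3.2]{vdk}. The lemma follows, since $S$ is a filtered
colimit of \'etale $R$-algebras.
\end{proof}

\section{Local rings of depth one}

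\begin{lemma}\label{dichotomy}
Let $A$ be a seminormal noetherian ring that is not normal. Then there
is a prime $\p$ with $\operatorname{depth} A_{\p} = 1$ such that the
strict henselization $(S,\m,k)$ of $A_{\p}$ has one of the following
properties.
\begin{enumerate}
\item[(a)] There are non-zero ideals $\m_1$ and $\m_2$ with
$\m = \m_1 \oplus \m_2$.
\item[(b)] The field $k$ has characteristic $p > 0$, and $\m$ is not
principal. Moreover, $\m$ is an ideal in a ring $B \supset S$ that has
a unit $\lambda$ such that $a = \lambda^p$ lies in $S$ and is not a
$p$th power in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Serre's criterion, there is a prime $\p$ such that $A_{\p}$ has
depth one and is not a discrete valuation ring. Seminormality is
preserved by localization~\cite{swan}, so we may assume that $A$ is
local with maximal ideal $\p$. Let $C$ be the set of elements $b$ of
the total ring of fractions with $b\p \subset A$. Then
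$C/A = \operatorname{Ext}^1_A(A/\p,A)$ is non-zero and of finite
length. Since $\p$ is not invertible, we have $\p C = \p$. Hence, $C$
is a finite $A$-algebra in which $\p$ is an ideal. If $b \in C$ and
$b^2 \in \p$, then also $b^3 \in \p$, so $b \in A$ by seminormality,
and therefore $b \in \p$. Thus $C/\p$ is reduced.

Put $B = C \otimes_A S$. This is a finite $S$-algebra that strictly
contains $S$. The ideal $\m$ is an ideal in $B$, it contains a
non-zero-divisor of $B$, and $B/\m$ is reduced. If $B$ is not local,
then it has a non-trivial idempotent $e$, because $S$ is henselian.
In this case, (a) holds with $\m_1 = e\m$ and $\m_2 = (1-e)\m$.

If $B$ is local, then $B/\m$ is a non-trivial finite field extension of
the separably closed field $k$. We let $\lambda \in B$ be an element
whose residue class is not in $k$ but has its $p$th power in $k$. Then
$\lambda^p \in S$, and its residue class is not a $p$th power in $k$.
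Since $\m/\m^2$ is a non-zero vector space over $B/\m$, its dimension
over $k$ is at least two. So~(b) holds.
\end{proof}

To treat case~(a), we recall from~\cite[Theorem~1.1]{afh} that a local
homomorphism $W \to V$ of noetherian local rings with $V$ complete has
a Cohen factorization $W \to W' \to V$. This means that $W'$ is a
complete noetherian local ring, that the first map is flat and local
with regular closed fiber, and that the second map is surjective. If
$W$ is regular, then so is $W'$, and a regular system of parameters of
$W$ extends to one of $W'$.

\begin{prop}\label{branches}
Let $(W,\n,k)$ be a regular local ring, let $I \subset \n^2$ be an
ideal, and suppose that the maximal ideal of $S = W/I$ is a direct sum
of ideals $\m = \m_1 \oplus \m_2$. For $i = 1,2$, let $S \to D_i$ be a
local homomorphism to a complete discrete valuation ring with
$\m_iD_i \neq 0$, and let $W \to W_i \to D_i$ be a Cohen factorization.
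Let $x \in \m_1$ generate $\m_1D_1$, and let $y \in \m_2$ generate
$\m_2D_2$. Then
$$\sigma^1\langle xt,y \rangle \neq 0$$
for the presentation $W \to W_1 \times W_2$ of
$S \to D_1 \times D_2$.
\end{prop}

\begin{proof}
Since $\m_1\m_2 = 0$, we have $\m_2D_1 = 0$ and $\m_1D_2 = 0$. We lift
$x$ and $y$ to $W$. Let $I_i$ be the kernel of $W_i \to D_i$, and let
$\n_i$ and $k_i$ be the maximal ideal and the residue field of $W_i$.
Put $T = \n/\n^2$, and note that $k_i \otimes_k T$ is a subspace of
$\n_i/\n_i^2$. We define $k$-linear maps $\ell_i \colon T \to k_i$ by
letting $\ell_1(w)$ and $\ell_2(w)$ be the residue classes of
$w/x \in D_1$ and $w/y \in D_2$, respectively.

Fix a regular system of parameters $w_1,\dots,w_n$ of $W$. To an
expression $g = \sum a_{jl}w_jw_l$ with $a_{jl} \in W$, we attach the
symmetric tensor
$$q(g) = \sum \bar{a}_{jl}(w_j \otimes w_l + w_l \otimes w_j)
\in T \otimes_k T.$$
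The $D_1$-module $I_1/I_1^2$ is free, since $W_1$ and $D_1$ are
regular. We claim that if $g$ maps into $I_1$, then its class in
$I_1/I_1^2$ is divisible by $x$, and the image of $g/x$ in
$\n_1/\n_1^2$ is $(\ell_1 \otimes \id)q(g)$.

To see this, choose $c_j \in W_1$ with $g_j = w_j - c_jx \in I_1$, and
put $h = \sum a_{jl}c_jc_l$. Then
$$g \equiv x^2h + x\sum a_{jl}(c_jg_l + c_lg_j) \mod I_1^2.$$
As $I_1$ is prime and does not contain $x$, it follows that
$h \in I_1$. Hence, $g/x$ is the class of
$$xh + \sum a_{jl}(c_jg_l + c_lg_j)
= \sum a_{jl}(c_jw_l + c_lw_j) - xh.$$
Since $xh \in \n_1^2$ and $\bar{c}_j = \ell_1(w_j)$, the claim follows.
The analogous statement holds for $I_2$, $y$, and $\ell_2$.

Suppose now that $\sigma^1\langle xt,y \rangle = 0$. By
Lemma~\ref{secondary}~(ii), there exists $g \in I$ with
$g \equiv xy$ modulo $I_1^2$ and $g \equiv 0$ modulo $I_2^2$. Applying
the claim to $g$ and to $xy$, we find that
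$$(\ell_1 \otimes \id)q(g)
= (\ell_1 \otimes \id)(x \otimes y + y \otimes x) = 1 \otimes y,
\qquad (\ell_2 \otimes \id)q(g) = 0.$$
The first equation shows that $(\ell_1 \otimes \ell_2)q(g) = 1$ in the
non-zero ring $k_1 \otimes_k k_2$. Since $q(g)$ is symmetric, the
second equation shows that the same element is zero. This is a
contradiction.
\end{proof}

\begin{prop}\label{inseparable}
Let $(S,\m,k)$ be a noetherian local ring with property~\emph{(b)} of
Lemma~\ref{dichotomy}. Then there exists $\xi \in NK_2(S)$ such that
$d\tau^1(\xi)$ has non-zero image in $\Omega^2_S \otimes_S k$.
\end{prop}

\begin{proof}
Since $\m$ is not principal, we can choose $x \in \m$ outside
$\m^2 + pS$. By the binomial formula, $(1-xt)^p = 1 - xz$ with
$z \in \m[t]$ and $z \equiv pt$ modulo $t^2$. The elements
$\lambda^{-1}z$ and $\lambda x$ lie in $\m[t]$, so we may form
$$\alpha = \{1-xt,a\} - \langle \lambda^{-1}z,\lambda x \rangle
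+ \langle z,x \rangle \in K_2(S[t,(1-xt)^{-1}]).$$
We have $S[1/x] = B[1/x]$. Hence, after inverting $x$, the class
$\alpha$ becomes
$$\{1-xt,\lambda^p\} - \{(1-xt)^p,\lambda x\} + \{(1-xt)^p,x\} = 0.$$
The elements $x$ and $1-xt$ generate the unit ideal of $S[t]$.
Therefore, by the Mayer--Vietoris sequence~\cite[Theorem~8.1]{tt},
$\alpha$ extends to a class $\xi \in K_2(S[t])$. It lies in $NK_2(S)$,
since $\alpha$ vanishes at $t = 0$. Its image in $K_2(S[t]/(t^2))$ is
$$\langle a^{-1}xt,a \rangle
- \langle p\lambda^{-1}t,\lambda x \rangle + \langle pt,x \rangle,$$
and Lemma~\ref{primary} gives
$$d\tau^1(\xi) = a^{-1}dx \wedge da
- d(p\lambda^{-1}) \wedge d(\lambda x).$$

Put $N = \m/(\m^2 + pS)$. Since $k$ is separable over $\mathbb{F}_p$,
the sequence
$$0 \to N \xrightarrow{\;d\;} \Omega^1_S \otimes_S k \to \Omega^1_k
\to 0$$
is exact~\cite[Theorems~25.2 and~26.9]{matsumura}. The second summand
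of $d\tau^1(\xi)$ lies in $\Lambda^2N$. The first does not, since $x$
is non-zero in $N$ and $da$ is non-zero in $\Omega^1_k$.
\end{proof}

\section{Completion}

In this section, $(R,\m)$ denotes a complete noetherian local ring.

\begin{prop}\label{completion}
Suppose that $R$ is the completion of a $K_n$-regular noetherian local
ring $A$. Let $M$ be an $R$-module, let $q \leqslant n$, and let
$NK(R) \to M[q]$ be an equivariant map. Then the image of
$NK_q(R) \to M$ is contained in $\bigcap_j \m^jM$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_d$ generate the maximal ideal of $A$. For every
$A$-algebra $A'$, the maps $[x_i]$ define an action of $\mathbb{N}^d$
on $NK(A')$. If $X$ is a spectrum with such an action and
$J \subset \{1,\dots,d\}$, then we write $X_J$ for the spectrum
obtained by inverting $[x_i]$ for $i \in J$. We write $X/x^j$ for the
iterated cofiber of $[x_1]^j,\dots,[x_d]^j$.

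We first recall Vorst's localization formula
$NK(A')[[x]^{-1}] \simeq NK(A'[1/x])$. The colimit of $A'[t]$ along
$t \mapsto xt$ is the ring $C = A' \oplus tA'[1/x][t]$. The map
$A' \to C$ is flat and an isomorphism modulo $x$. By
excision~\cite[Theorem~7.1]{tt}, it induces an equivalence of
$K$-theory with support in $V(x)$. Since $C[1/x] = A'[1/x][t]$, the
formula follows from the localization
sequence~\cite[Theorem~7.4]{tt}.

By this formula and Mayer--Vietoris, the total fiber of the cube
$J \mapsto NK(A')_J$ is the fiber of
$$K(A'[t] \text{ on } V(x_1,\dots,x_d)) \to
K(A' \text{ on } V(x_1,\dots,x_d)).$$
By excision again, $A \to R$ induces an equivalence of these fibers.
Hence, if $X$ is the fiber of $NK(A) \to NK(R)$, then the cube
$J \mapsto X_J$ has trivial total fiber. Since $X_J/x^j \simeq 0$ for
non-empty $J$, we conclude that $X/x^j \simeq 0$. Thus
$$NK(R)/x^j \simeq NK(A)/x^j,$$
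and the right-hand side has no homotopy in degrees $\leqslant n$. It
follows that for every $j$, the composite
$$NK_q(R) \to M \to \pi_q(M[q]/x^j) = M/(x_1^j,\dots,x_d^j)M$$
is zero, which proves the proposition.
\end{proof}

\begin{lemma}\label{separated}
Let $V$ be a noetherian $R$-algebra whose Jacobson radical contains
$\m V$. Let $N$ be a finite $V$-module, and let $N_0 \subset N$ be a
finite $R$-submodule. Then $N/N_0$ is $\m$-adically separated.
\end{lemma}

\begin{proof}
By Krull's intersection theorem, $N$ is separated. Hence, the
submodules $N_0 \cap \m^jN$ have zero intersection. Since $R$ is
complete, Chevalley's lemma shows that they define the $\m$-adic
topology on $N_0$. So $N_0$ is complete in the topology induced from
$N$, and is therefore closed.
\end{proof}

\begin{lemma}\label{forms}
Let $\p \subset R$ be a prime whose residue field $\kappa$ has
characteristic $p > 0$. Then for every $q$, the submodule
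$\bigcap_j \m^j\Omega^q_R$ maps to zero in
$\Omega^q_R \otimes_R \kappa$.
\end{lemma}

\begin{proof}
We may assume that $\p \neq \m$. It suffices to show that the
derivations $R \to R/\p$ separate the points of
$\Omega^1_R \otimes_R \kappa$. Indeed, their exterior products then
separate the points of $\Omega^q_R \otimes_R \kappa$, and these map
$\bigcap_j \m^j\Omega^q_R$ into $\bigcap_j \m^j(R/\p) = 0$.

Write $R/pR$ as a quotient of a power series ring $P$ over a field.
Then $\Omega^1_R \otimes_R \kappa$ is the quotient of
$\Omega^1_P \otimes_P \kappa$ by a finite-dimensional subspace. If a
space of linear forms separates the points of a vector space, then
those forms in it that vanish on a given finite-dimensional subspace
separate the points of the quotient. We may therefore assume that
$R = P$.

Let $f_1,\dots,f_h \in \p$ be a regular system of parameters of
$R_{\p}$. A given element of $\Omega^1_R \otimes_R \kappa$ lies in the
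span of $df_1,\dots,df_h,da_1,\dots,da_r$, where the $a_i \in R$ have
$p$-independent images in $\kappa$. After multiplying by the $p$th
power of an element of $\m \smallsetminus \p$, we may assume that
$a_i \in \m$. In $R' = R[[Z_1,\dots,Z_r]]$, let $\p'$ be the ideal
generated by $\p$ and the $Z_i^p - a_i$. Then $R'/\p'$ is free of rank
$p^r$ over $R/\p$, and its generic fiber is a field. So $\p'$ is a
prime of height $h+r$, and the $f_j$ and $Z_i^p - a_i$ generate
$\p'R'_{\p'}$. By Nagata's Jacobian
criterion~\cite[Theorem~30.10]{matsumura}, there are $h+r$ derivations
of $R'$ whose Jacobian determinant on these generators is not in $\p'$.
Every derivation annihilates $Z_i^p$. Hence, the resulting derivations
$R \to R'/\p' \cong (R/\p)^{p^r}$ separate the points of the span of
the $df_j$ and $da_i$.
\end{proof}

\begin{lemma}\label{cover}
There is a regular $R$-algebra $V$ essentially of finite type with the
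following properties.
\begin{enumerate}
\item[(i)] The Jacobson radical of $V$ contains $\m V$.
\item[(ii)] For every map $R \to O$ to a valuation ring, there is an
injective local homomorphism of valuation rings $O \to O'$ such that
$R \to O'$ factors through $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R$ is excellent. By Gabber's weak local uniformization
theorem~\cite[Expos\'e~VII, Th\'eor\`eme~1.1]{ilo}, $\Spec R$ has a
finite covering for the alteration topology by regular schemes of
finite type, which we may take to be affine. Let $\Spec V_0$ be their
disjoint union. Maps from valuation rings lift, after an extension,
along \'etale coverings and along proper surjections. Hence, $V_0$
satisfies~(ii). We let $V$ be the localization of $V_0$ at
$1 + \m V_0$, so that~(i) holds.

Given $R \to O$, choose a valuation ring of the residue field of $O$
that dominates the image of $R$, and let $O_+ \subset O$ be its inverse
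image. Then $O_+$ is a valuation ring, and $R \to O_+$ is local. There
is an extension $O_+ \to O'_+$ such that $R \to O'_+$ factors through
$V_0$, and hence through $V$. We let $O'$ be the localization of $O'_+$
at a prime lying over the maximal ideal of $O$.
\end{proof}

\section{Proof of Theorems~\ref{seminormal}, \ref{analytic},
and~\ref{dubois}}

We use repeatedly that a noetherian local domain that is not a field is
dominated by a discrete valuation
ring~\cite[Proposition~7.1.7]{ega}, and hence by a complete one.

\begin{proof}[Proof of Theorem~\ref{seminormal}]
Suppose that $A$ is not normal, and let $S$ be as in
Lemma~\ref{dichotomy}. By Lemma~\ref{etale}, we have $NK_2(S) = 0$. In
case~(b), this contradicts Proposition~\ref{inseparable}.

In case~(a), write $\widehat{S} = W/I$ with $(W,\n)$ regular local and
$I \subset \n^2$. Since $S$ is reduced, $\m_i$ is not nilpotent, so
some prime of $\widehat{S}$ does not contain $\m_i$. Hence, there is a
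local homomorphism $\widehat{S} \to D_i$ to a complete discrete
valuation ring with $\m_iD_i \neq 0$. Choose $x \in \m_1$ and
$y \in \m_2$ that generate $\m_1D_1$ and $\m_2D_2$. By
Proposition~\ref{branches}, the class
$\langle xt,y \rangle \in NK_2(S)$ has non-zero image in
$NK_2(\widehat{S})$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{analytic}]
Put $R = \widehat{A}$, let $\m_R$ be its maximal ideal, and let $V$ be
as in Lemma~\ref{cover}. Suppose first that $A$ is $K_1$-regular. If
$\nu \in R$ is nilpotent, then $\nu = \tau^0(1+\nu t)$ is zero by
Proposition~\ref{completion}. So $R$ is reduced. By
Lemma~\ref{cover}~(ii), the map $\Spec V \to \Spec R$ is surjective,
and hence $R \subset V$. Let $c,e \in R$ satisfy $c^3 = e^2$. As $V$ is
normal, there exists $b \in V$ with $b^2 = c$ and $b^3 = e$. By
Lemma~\ref{secondary}~(i) and Proposition~\ref{completion}, the class
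of $b$ lies in $\bigcap_j \m_R^j(V/R)$, which is zero by
Lemma~\ref{separated}. Thus $R$ is seminormal.

Suppose next that $A$ is $K_2$-regular and that $R$ is not normal. We
apply Lemma~\ref{dichotomy} to $R$ and obtain $\p$ and $(S,\m,k)$.

In case~(b), let $\xi \in NK_2(S)$ be as in
Proposition~\ref{inseparable}. By Lemmas~\ref{primary} and~\ref{etale},
we can write $\tau^1(\xi) = \sum s_i\omega_i$ with $s_i \in S$ and with
$\omega_i$ in the image of $\tau^1 \colon NK_2(R) \to \Omega^1_R$.
Proposition~\ref{completion} shows that
$\omega_i \in \bigcap_j \m_R^j\Omega^1_R$, and therefore
$d\omega_i \in \bigcap_j \m_R^j\Omega^2_R$. By Lemma~\ref{forms}, the
form
$$d\tau^1(\xi) = \sum (ds_i \wedge \omega_i + s_i\,d\omega_i)$$
vanishes in $\Omega^2_S \otimes_S k$. This contradicts the choice of
$\xi$.

In case~(a), choose for $i = 1,2$ a local homomorphism $S \to O$ to a
valuation ring with $\m_iO \neq 0$. Lemma~\ref{cover}~(ii) gives a map
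$V \otimes_R S \to O'$. Its source is noetherian. Let
$\q \subsetneq \q'$ be the inverse images of the zero ideal and the
maximal ideal of $O'$, and let $D_i$ be a complete discrete valuation
ring that dominates the localization of $(V \otimes_R S)/\q$ at $\q'$.
Then $S \to D_i$ is local, $\m_iD_i \neq 0$, and $R \to D_i$ factors
through $V$.

We now choose compatible presentations. Write $R$ as a quotient of a
regular local ring $W_0$. Then $S$ is a quotient of the strict
henselization of $W_0$ at the inverse image of $\p$. Dividing this ring
by part of a regular system of parameters, we obtain a regular local
$W_0$-algebra $(W,\n)$ with $S = W/I$ and $I \subset \n^2$. Let
$W \to W_i \to D_i$ be Cohen factorizations. Write $V$ as a quotient of
a localization $W'$ of a polynomial ring in finitely many variables
over $W_0$. Since $W_i \to D_i$ is a surjection of local rings, the map
$V \to D_i$ lifts to a $W_0$-algebra map $W' \to W_i$. We thus have a
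map from the presentation $W_0 \to W'$ of $R \to V$ to the presentation
$W \to W_1 \times W_2$ of $S \to D_1 \times D_2$.

The module $Q$ attached to the first presentation is $\m_R$-adically
separated by Lemma~\ref{separated}. Hence, $\sigma^1$ vanishes on
$NK_2(R)$ by Proposition~\ref{completion}. By naturality, the map
$\sigma^1$ attached to the second presentation vanishes on the image of
$NK_2(R)$. Since it is equivariant and annihilates the image of $V_m$
for $m \geqslant 2$, Lemma~\ref{etale} shows that it vanishes on all of
$NK_2(S)$. This contradicts Proposition~\ref{branches}. So $R$ is
normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dubois}]
Suppose that $A$ is not normal, and let $\p$ and $(S,\m,k)$ be as in
Lemma~\ref{dichotomy}. Choose a non-zero-divisor $u \in \p$. It acts
injectively on $\Omega^1_{S/F} = \Omega^1_{A/F} \otimes_A S$.

In case~(a), choose $x \in \m_1$ and $y \in \m_2$ outside $\m^2$. They
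are linearly independent in $\m/\m^2$. The form $x\,dy = -y\,dx$ is
annihilated by $\m$, so it is zero, and hence $dx \wedge dy = 0$. This
is impossible, because $F$ is perfect and
$\m/\m^2 \to \Omega^1_{S/F} \otimes_S k$ is therefore injective. In
case~(b), the element $a$ is a $p$th power in $S[1/u]$. So $da$ is
annihilated by a power of $u$, and hence is zero. This is also
impossible, since $da$ is non-zero in $\Omega^1_{k/F}$.

Finally, in characteristic zero, $H^0(\underline{\Omega}^0_{A/F})$ is
the seminormalization of $A$, and if $A$ is reduced, then
$H^0(\underline{\Omega}^1_{A/F})$ is torsion-free;
see~\cite[Sections~4 and~7]{hj}. Thus a $1$-Du~Bois algebra satisfies
both hypotheses.
\end{proof}

\end{document}
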